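\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Quasi-polynomial orbit growth for billiards in arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every polygon with $k$ vertices the number of generalized diagonals of length at most $L$ is $O\big(\exp(6\sqrt{k}\,(\log L)^{3/2})\big)$. The same bound holds for the complexity of the billiard and for the number of bands of periodic orbits. No condition is imposed on the angles. This solves Katok's problem of finding an explicit subexponential estimate for the orbit growth of polygonal billiards. One step of the proof resembles the method of polynomial divergence used to compute the slow entropy of unipotent actions.
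\end{abstract}

\section{Introduction}

Systems of zero entropy can be told apart by the subexponential growth of their orbits. The slow entropy of Katok and Thouvenot \cite{KT} measures this growth once a suitable scale has been found. For unipotent actions on homogeneous spaces the scale is polynomial and the exponent is known exactly \cite{KVW,KKVW}. Billiards in polygons form another basic family of parabolic systems, since nearby orbits separate linearly as long as they hit the same sides. But billiard orbits are also separated by the vertices, and for a general polygon the correct scale is unknown.

The basic quantity is the number $S_Q(L)$ of \emph{generalized diagonals} of length at most $L$ in a polygon $Q$, that is, of orbits which begin and end at vertices. If all angles of $Q$ are rational multiples of $\pi$, then $S_Q(L)$ has quadratic growth by the work of Masur \cite{Mas1,Mas2}. For an arbitrary polygon, Katok \cite{Kat} proved in 1987 that $L^{-1}\log S_Q(L)\to0$. His argument and the later proofs of zero entropy \cite{GKT,GH} give no rate. Katok asked for an explicit subexponential estimate and placed the question of orbit growth among his five most resistant problems in dynamics \cite{Kat5}; see also \cite[Section 4]{Has} and \cite{Gut}.

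The closest earlier results are due to Scheglov. For \emph{almost every triangle} he obtained the bound $\exp(L^{\sqrt3-1+\epsilon})$ \cite{Sch1}, and later $\exp(L^{\epsilon})$ for every $\epsilon>0$ \cite{Sch2}. Polynomial bounds are known for the orbits with a fixed initial direction \cite{GT}, for the orbits issued from a typical point \cite{GR}, and along subsequences of times for topologically typical polygons \cite{KNT}. To our knowledge, no explicit subexponential bound valid for all polygons has appeared.

Let $p_Q(n)$ be the complexity of the billiard, and let $P_Q(L)$ be the number of bands of periodic orbits of length at most $L$ (see Section \ref{sec:defbill}). We prove the following.

\begin{theorem}\label{thm:main}
Let $Q$ be any simple polygon with $k$ vertices, convex or not. There is $C>0$ such that for all $L\geq1$ and $n\geq1$,
\[
S_Q(L)+P_Q(L)\leq C\exp\big(6\sqrt{k}\,(\log L)^{3/2}\big),\qquad
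p_Q(n)\leq C\exp\big(6\sqrt{k}\,(\log n)^{3/2}\big).
\]
\end{theorem}

\begin{remark}
In the language of \cite{KT}, the symbolic system of every polygonal billiard has finite topological slow entropy at the scale $a_n(t)=\exp(t(\log n)^{3/2})$. The bound is new even for almost every triangle.
\end{remark}

\begin{remark}
The growth is conjectured to be polynomial, and Katok conjectured that $S_Q(L)=O(L^{2+\epsilon})$. We do not prove either statement. Our bound has the form $L^{O(\sqrt{\log L})}$.
\end{remark}

One step of our argument resembles the method of Kanigowski, Kunde, Vinhage and Wei \cite[Sections 3 and 4]{KKVW}. The displacement between two unipotent orbits is a polynomial, and a polynomial that is controlled on a large range has small coefficients. This identifies the Bowen balls as boxes, and covering arguments then turn the local estimate into a count. For billiards the method cannot be applied as it stands. The vertices cut phase space into cells with no common size, and a volume estimate says nothing about the number of very small cells.

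We therefore treat each cell at its own scale. The cells are \emph{beams} of rays issued from a vertex. The role of the polynomial is played by the transverse distance between two vertices as a function of the direction of observation. To first order this function is linear, and its slope is the distance between the vertices. We cover the end of a beam by $O(K)$ boxes. If two vertices fall into one box and stay visible over a range of directions comparable to the width of the beam, then the slope is small, and we find a generalized diagonal that is $K$ times shorter (Lemma \ref{lem:short}). So either a beam splits into $O(K)$ pieces when the length is doubled, or the new pieces can be charged to much shorter diagonals. Two facts keep the charging under control: the rotations in the unfoldings commute, and the widths of the beams occupy only polynomially many dyadic scales (Proposition \ref{prop:scales}). No result of \cite{KKVW} is needed in the proofs.

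Some ingredients are classical. The polynomial growth of the group of rotations underlies the directional estimates of \cite{GT}. Partitions of a corner by generalized diagonals are used in \cite{Sch1,Sch2}. Sliding a segment until it meets a singularity is a standard device for translation surfaces.

The argument is best carried out on flat surfaces, where it gives the following statement. It also covers polygons with holes and the surfaces of convex polyhedra.

\begin{theorem}\label{thm:flat}
Let $S$ be a flat surface with arbitrary cone angles, triangulated with $E$ edges. There is $C>0$ such that for all $L\geq1$ the number of saddle connections of length at most $L$ is at most
\[
C\exp\big(2\sqrt{3E+5}\,(\log L)^{3/2}\big).
\]
\end{theorem}

\subsection*{Plan of the paper}
Sections \ref{sec:defbill} and \ref{sec:defflat} contain the definitions. In Section \ref{sec:prelim} we introduce words, unfoldings and beams. Section \ref{sec:first} contains a short doubling estimate, which already gives the bound $\exp(C(\log L)^2)$. In Section \ref{sec:div} we refine it using linear divergence and prove Theorem \ref{thm:flat}. Theorem \ref{thm:main} is deduced in Section \ref{sec:bill}. Section \ref{sec:rational} illustrates the method in the rational situation. Appendix \ref{app} contains a lemma on the values of linear forms.

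\subsection{Orbit growth in polygons}\label{sec:defbill}
A billiard orbit in $Q$ stops when it reaches a vertex. The \emph{complexity} $p_Q(n)$ is the number of sequences of $n$ sides that are hit consecutively by some orbit. Every periodic orbit belongs to a maximal \emph{band} of parallel periodic orbits. We write $P_Q(L)$ for the number of bands that contain an orbit of length at most $L$.

\subsection{Flat surfaces}\label{sec:defflat}
A \emph{flat surface} is a closed connected oriented surface $S$ obtained from finitely many Euclidean triangles by gluing their sides in pairs by isometries. Let $\Sigma\subset S$ be the set of vertices. Every closed oriented surface with a flat metric and a finite nonempty set of cone points has such a presentation, for instance its Delaunay triangulation \cite{Thu}.

Geodesics are straight lines in $S\setminus\Sigma$. A \emph{saddle connection} is an oriented geodesic segment with both endpoints in $\Sigma$ and no point of $\Sigma$ in its interior. We write $\ell(\gamma)$ for its length and $\bar\gamma$ for its reverse. We write $|\gamma|$ for the number of times it crosses an edge, so that $|\gamma|=0$ exactly when $\gamma$ is an edge. For real $t\geq0$ put
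\[
N(t)=\#\{\gamma:\ |\gamma|\leq t\}.
\]

\section{Preliminaries on flat surfaces}\label{sec:prelim}

Fix a flat surface $S$ with $F$ triangles and $E=3F/2$ edges. Let $\eta$ be the smallest angle of a triangle. The letter $C$ denotes constants that depend only on $S$ and its triangulation.

\subsection{Charts and holonomy}
For each triangle fix an orientation-preserving isometric embedding into $\C$, called its \emph{chart}. Directions in a triangle are then elements of $\T=\R/2\pi\Z$. When a geodesic crosses an edge $e$, its direction, read in the charts, changes by $\pm\rho_e$ for a fixed $\rho_e\in\T$. Put
\begin{equation}\label{eq:G}
G_n=\Big\{\sum_e k_e\rho_e:\ k_e\in\Z,\ |k_e|\leq n\Big\},\qquad \#G_n\leq(2n+1)^E .
\end{equation}
Let $\theta(\gamma)$ be the initial direction of a saddle connection $\gamma$, read in the chart of its first triangle. For an edge we use the triangle on its left. If $|\gamma|\geq1$, then
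\begin{equation}\label{eq:rev}
\theta(\gamma)\in\theta(\bar\gamma)+\pi+G_{|\gamma|}.
\end{equation}

\subsection{Words and unfoldings}
The \emph{word} of a geodesic segment is the sequence of sides through which it leaves the successive triangles. A word of length $m$ determines a chain of $m+1$ triangles. We \emph{unfold} the chain by placing the first triangle in $\C$ by its chart and each further triangle next to the preceding one. The segment then becomes straight. The unfolded triangles may overlap, and this will not matter.

A saddle connection with $|\gamma|\geq1$ starts at the vertex opposite to the first side it crosses and ends at the vertex opposite to the last one. Hence it is determined by its word. In particular $N(t)$ is finite.

\begin{lemma}\label{lem:length}
There are $\ell_0>0$ and $C_0\geq1$ such that a geodesic segment of length $\ell$ crosses at most $C_0(1+\ell)$ edges, and every saddle connection satisfies
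\[
\ell(\gamma)\geq\ell_0,\qquad |\gamma|\leq C_0\,\ell(\gamma),\qquad \ell(\gamma)\leq C_0(|\gamma|+1).
\]
\end{lemma}

\begin{proof}
A segment passing through a triangle cuts off one corner, on its left or on its right. A run of consecutive triangles with the corner on the same side turns about a single vertex, so it contains fewer than $\pi/\eta$ triangles. Where the side changes, the segment joins two opposite sides of a quadrilateral formed by two adjacent triangles. There are finitely many such quadrilaterals, so this costs a definite length. The first claim follows.

Let $\ell_0$ be the smallest altitude of a triangle. Then $\ell(\gamma)\geq\ell_0$, and the second inequality follows from the first claim after increasing $C_0$. The third holds as soon as $C_0$ exceeds the diameters of the triangles.
\end{proof}

\subsection{Beams}
The triangles have $3F$ corners. For a corner $c$, let $I_c\subset\T$ be the open arc of directions pointing from its vertex into the interior of its triangle. Each direction in $I_c$ defines a ray, which we follow until it meets $\Sigma$.

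\begin{definition}[Beam]
Let $n\geq1$. Remove from $I_c$ the directions of the saddle connections $\gamma$ that start in $c$ and have $|\gamma|<n$. The remaining open arcs, labelled by $c$, are the \emph{$n$-beams} of $c$. The \emph{width} $|\alpha|$ of a beam $\alpha$ is its length as an arc.
\end{definition}

When $n$ is fixed and $|\gamma|\geq n$, we write $\alpha(\gamma)$ for the $n$-beam containing $\gamma$ and $\beta(\gamma)$ for the $n$-beam containing $\bar\gamma$.

\begin{lemma}\label{lem:beams}
Let $n\geq1$.
\begin{enumerate}
\item[(1)] There are at most $N(n)$ $n$-beams.
\item[(2)] All rays of an $n$-beam cross at least $n$ edges, and their words have the same first $n$ letters.
\item[(3)] A saddle connection with $n\leq|\gamma|\leq2n$ is determined by $\alpha(\gamma)$, $\beta(\gamma)$ and $|\gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $3F+\#\{\gamma:1\leq|\gamma|<n\}$ beams, and $3F$ is the number of oriented edges. This gives (1). The rays that meet $\Sigma$ before crossing $n$ edges have been removed. On the other rays the first $n$ letters are locally constant, which gives (2). By (2), $\alpha(\gamma)$ determines the first $n$ letters of the word of $\gamma$, and $\beta(\gamma)$ determines the last $n$. This gives (3).
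\end{proof}

\section{A first doubling estimate}\label{sec:first}

The next proposition is not needed later. We include it because it shows in the simplest form why the growth is quasi-polynomial.

\begin{proposition}\label{prop:first}
We have $N(2n)\leq Cn^{E+1}N(n)$ for all $n\geq1$. Consequently $\log N(n)=O((\log n)^2)$.
\end{proposition}

\begin{proof}
Fix $t\in\T$ and consider the pairs $(\alpha,\beta)$ of $n$-beams with $\alpha\cap(\beta+t)\neq\emptyset$. Add to each arc its initial point. If two arcs meet, then one of them contains the initial point of the other. The beams of one corner are disjoint, so each point lies in at most $3F$ beams. Hence there are at most $6F\,N(n)$ such pairs.

If $n\leq|\gamma|\leq2n$, then by \eqref{eq:rev} the pair $(\alpha(\gamma),\beta(\gamma))$ is of this kind for some $t\in\pi+G_{2n}$. By Lemma \ref{lem:beams}(3), there are at most $(n+1)\cdot\#G_{2n}\cdot6F\,N(n)$ such $\gamma$. The first claim now follows from \eqref{eq:G}, and the second follows by iterating it along powers of $2$.
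\end{proof}

\section{Linear divergence and the growth of saddle connections}\label{sec:div}

\subsection{The widths of beams}
We have no polynomial lower bound for the width of a beam. What we need instead is that the widths take few orders of magnitude. A \emph{dyadic interval} is an interval $[2^{-j},2^{1-j})$ with $j\in\Z$.

\begin{proposition}\label{prop:scales}
For $n\geq2$, the widths of all $n$-beams lie in a union of at most $Cn^{2E+1}$ dyadic intervals.
\end{proposition}

\begin{proof}
Let $V\subset\C$ be the set of oriented side vectors of the triangles in their charts, so that $\#V\leq6F$. An $n$-beam $\alpha$ is bounded by two saddle connections, possibly edges, each crossing fewer than $n$ edges. Let $z,z'\in\C$ be their unfolded vectors in the chart of the corner of $\alpha$. Then
\[
\sin|\alpha|=\frac{|\Im(\bar zz')|}{|z||z'|},\qquad \ell_0\leq|z|,|z'|\leq C_0n .
\]
Since $|\alpha|\leq\pi-2\eta$, the width is comparable to its sine. Therefore
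\begin{equation}\label{eq:width}
C^{-1}n^{-2}\,|\Im(\bar zz')|\leq|\alpha|\leq C\,|\Im(\bar zz')|.
\end{equation}

Each of the two saddle connections lies in a chain of at most $n$ triangles. Its endpoints can be joined by a path of sides that uses at most one side of each triangle of the chain. So $z$ and $z'$ are sums of at most $n$ vectors $e^{ig}v$ with $g\in G_n$ and $v\in V$. Hence $\Im(\bar zz')$ is a sum of at most $n^2$ elements of the set
\[
\Xi=\{\Im(e^{ig}\bar vv'):\ g\in G_{2n},\ v,v'\in V\}.
\]
This set does not depend on $\alpha$, and it has $d\leq Cn^E$ elements. By Lemma \ref{lem:forms} with $H=n^2$, the absolute values of the nonzero sums lie in at most $Cn^{2E}\log n$ dyadic intervals. By \eqref{eq:width}, each of these accounts for at most $C\log n$ dyadic intervals of widths.
\end{proof}

\subsection{Close vertices and short saddle connections}\label{sec:close}
Fix an $n$-beam $\alpha$ and unfold the first $n$ letters of its rays, with the vertex of $\alpha$ at the origin. Let $e\subset\C$ be the unfolded $n$-th edge crossed.

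Let $\gamma$ be a saddle connection in $\alpha$ with $n\leq|\gamma|<2n$. Continue the unfolding along $\gamma$ and let $b_\gamma\in\C$ be its endpoint. The edge $e$ is the $(|\gamma|-n+1)$-th edge crossed by $\bar\gamma$, and $|\gamma|-n+1\leq n$. So Lemma \ref{lem:beams}(2) gives:
\begin{equation}\label{eq:reach}
\text{every ray of $\beta(\gamma)$, unfolded from $b_\gamma$, crosses $e$ before it meets $\Sigma$.}
\end{equation}
Until then it crosses the same sides as $\bar\gamma$. Let $J_\gamma\subset\T$ be the arc of directions of these unfolded rays after reversal, so that they point from $e$ to $b_\gamma$. Then $J_\gamma$ is open, has length $|\beta(\gamma)|$, and contains $\theta(\gamma)$.

The following lemma is the analogue, in degree one, of the estimates on coefficients of polynomials in \cite[Section 3.1]{KKVW}.

\begin{lemma}\label{lem:short}
Let $\gamma\neq\gamma'$ be saddle connections in $\alpha$ with $n\leq|\gamma|,|\gamma'|<2n$. Suppose that $0<\psi_0\leq\pi/2$ and
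\[
[\vartheta-\psi_0,\vartheta+\psi_0]\subset J_\gamma\cap J_{\gamma'} .
\]
Let $w$ be the distance between the lines of direction $\vartheta$ through $b_\gamma$ and $b_{\gamma'}$. Then, after possibly exchanging $\gamma$ and $\gamma'$, there is a saddle connection $\sigma$ issued from the endpoint of $\gamma$ such that
\[
\ell(\sigma)\leq\frac{\pi w}{2\psi_0}.
\]
Moreover, $\sigma$ is obtained from the ray of $\beta(\gamma)$ corresponding to $\vartheta$ by turning about this endpoint through an angle $\psi\leq\min\{\pi/2,\ \pi w/(2\ell_0)\}$.
\end{lemma}

\begin{proof}
Use orthonormal coordinates $(x,y)$ in which the $y$-axis has direction $\vartheta$. After exchanging $\gamma$ and $\gamma'$, translating, and changing the sign of $x$ if necessary, we have
\[
b_\gamma=(0,0),\qquad b_{\gamma'}=(w,y')\quad\text{with }y'\leq0 .
\]
By \eqref{eq:reach}, the lines $x=0$ and $x=w$ cross the interior of $e$ below $b_\gamma$ and $b_{\gamma'}$ respectively. For $t\in[0,w]$, let $R_t$ be the geodesic that leaves the point of $e$ with abscissa $t$ in the direction $\vartheta$. We unfold each $R_t$ along its own word, so that it lies on the line $x=t$. All of them start at negative height.

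The geodesic $R_0$ ends at $b_\gamma$ and crosses the same sides as the part of $\gamma$ beyond $e$. The same holds for $R_w$ and $\gamma'$. If $w=0$, then $\gamma$ and $\gamma'$ have the same word. So $w>0$.

Call $t$ \emph{blocked} if $R_t$ meets $\Sigma$ at a height $y\leq0$. Both $0$ and $w$ are blocked. By Lemma \ref{lem:length}, only finitely many words can occur below height $0$, so there are finitely many blocked values. Let $t_0\leq w$ be the least positive one, and let $c=(t_0,y_c)$ be the vertex met by $R_{t_0}$. Thus $y_c\leq0$.

Consider the trapezoid formed by the points on or above $e$ with $0<x<t_0$ and $y\leq0$. The geodesics $R_t$ define a local isometry from it into $S\setminus\Sigma$. This map extends continuously to the closure. The extension agrees with $R_0$ on the left side, and with $R_{t_0}$ on the right side up to $c$. The open segment from $b_\gamma$ to $c$ lies in the trapezoid. Its image is therefore a saddle connection $\sigma$ issued from the endpoint of $\gamma$. Let $\psi\in(0,\pi/2]$ be the angle between $\sigma$ and the reverse of $R_0$. Then
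\begin{equation}\label{eq:linear}
t_0=\ell(\sigma)\sin\psi .
\end{equation}

Suppose that $\psi\leq\psi_0$. Then $\sigma$ is a ray of $\beta(\gamma)$, and by \eqref{eq:reach} its unfolding crosses $e$. This is impossible, because $b_\gamma$ and $c$ both lie strictly above the line containing $e$. Hence $\psi>\psi_0$. Since $\sin\psi\geq2\psi/\pi$, equation \eqref{eq:linear} gives $\ell(\sigma)\,\psi\leq\pi w/2$. Both estimates follow, the second because $\ell(\sigma)\geq\ell_0$.
\end{proof}

\subsection{Covering a beam}
Fix an integer $n\geq2$ and a real number $K\geq1$. Let
\[
\mathcal S=\{\gamma:\ n\leq|\gamma|<2n,\ \ |\alpha(\gamma)|\leq|\beta(\gamma)|\}.
\]
If $n\leq|\gamma|<2n$, then $\gamma$ or $\bar\gamma$ belongs to $\mathcal S$. Hence
\begin{equation}\label{eq:S}
N(2n-1)\leq N(n)+2\,\#\mathcal S .
\end{equation}
Put $C_1=1+1/\ell_0$ and $G_*=G_{\lceil\pi/(2\eta)\rceil+2}$. Neither depends on $n$ or $K$.

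\begin{definition}[Thin saddle connection]\label{def:thin}
We call $\gamma\in\mathcal S$ \emph{thin} if there are a saddle connection $\sigma$ with $|\sigma|\leq n/K$, an element $g\in G_*$, and a real number $\delta$ such that
\[
\theta(\sigma)=\theta(\bar\gamma)+g+\delta,\qquad|\delta|\leq C_1\,n\,|\alpha(\gamma)| .
\]
\end{definition}

\begin{lemma}\label{lem:fat}
Each $n$-beam contains at most $261\,C_0^2K$ elements of $\mathcal S$ that are not thin.
\end{lemma}

\begin{proof}
Let $\alpha$ be an $n$-beam with width $\varphi<\pi$ and midpoint $\theta_0$. We use the notation of Section \ref{sec:close}.

Let $\gamma\in\mathcal S$ lie in $\alpha$. Since $|\beta(\gamma)|\geq\varphi$, the arc $J_\gamma$ contains an open arc $J'$ of length $\varphi$ with $\theta(\gamma)\in J'$. All points of $J'$ are within $3\varphi/2$ of $\theta_0$. The middle half of $J'$ has length $\varphi/2$, so it contains a point $\vartheta=\theta_0+i\varphi/4$ with $i\in\Z$ and $|i|\leq4$. Choose such an $i$ for each $\gamma$. Then
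\begin{equation}\label{eq:grid}
[\vartheta-\varphi/4,\vartheta+\varphi/4]\subset J_\gamma,\qquad|\vartheta-\theta(\gamma)|\leq\varphi .
\end{equation}
Let $x_\gamma$ be the signed distance from $b_\gamma$ to the line of direction $\vartheta$ through the origin. By \eqref{eq:grid} and Lemma \ref{lem:length},
\[
|x_\gamma|\leq\ell(\gamma)\,\varphi\leq2C_0n\varphi .
\]
Divide $[-2C_0n\varphi,2C_0n\varphi]$ into at most $29C_0^2K$ intervals of length at most
\[
w_0=\frac{n\varphi}{7C_0K}.
\]
Sort the $\gamma$ according to $i$ and to the interval containing $x_\gamma$. There are at most $9\cdot29\,C_0^2K$ classes. It remains to show that of any two members of one class, at least one is thin.

Apply Lemma \ref{lem:short} to two such members, with $\psi_0=\varphi/4$ and $w\leq w_0$. For one of them, say $\gamma$, we obtain a saddle connection $\sigma$ and an angle $\psi\leq\pi/2$ with
\[
|\sigma|\leq C_0\ell(\sigma)\leq\frac{2\pi C_0w_0}{\varphi}\leq\frac nK,
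\qquad
\psi\leq\frac{\pi w_0}{2\ell_0}\leq\frac{n\varphi}{\ell_0}.
\]
The ray of $\beta(\gamma)$ corresponding to $\vartheta$ starts in the same corner as $\bar\gamma$. By \eqref{eq:grid}, it makes an angle at most $\varphi$ with $\bar\gamma$. Turning it through $\psi$ crosses at most $\pi/(2\eta)+1$ edges, and one more change of chart may be needed if $\sigma$ is an edge. Thus $\theta(\sigma)=\theta(\bar\gamma)+g+\delta$ with $g\in G_*$ and $|\delta|\leq\varphi+\psi\leq C_1n\varphi$. So $\gamma$ is thin.
\end{proof}

\begin{lemma}\label{lem:thin}
The number of thin elements of $\mathcal S$ is at most $Cn^{3E+4}N(n/K)$.
\end{lemma}

\begin{proof}
To a thin $\gamma$ we attach the following data:
\begin{itemize}
\item a saddle connection $\sigma$ and an element $g\in G_*$ as in Definition \ref{def:thin};
\item an element $g'\in G_{2n}$ with $\theta(\gamma)=\theta(\bar\gamma)+\pi+g'$, given by \eqref{eq:rev};
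\item the integer $j$ with $|\alpha(\gamma)|\in[2^{-j},2^{1-j})$;
\item the integer $|\gamma|$.
\end{itemize}
By \eqref{eq:G} and Proposition \ref{prop:scales}, the number of possible data is at most
\[
C\,N(n/K)\cdot n^E\cdot n^{2E+1}\cdot n .
\]

Fix the data, and let $A$ be the set of directions within $2C_1n2^{-j}$ of $\theta(\sigma)-g$. Then $\beta(\gamma)$ meets $A$, and $\alpha(\gamma)$ meets $A+\pi+g'$. Both beams have width at least $2^{-j}$, because $\gamma\in\mathcal S$. An arc of length at most $4C_1n2^{-j}$ meets at most $4C_1n+2$ disjoint arcs of length at least $2^{-j}$. So there are at most $3F(4C_1n+2)$ possibilities for each of $\alpha(\gamma)$ and $\beta(\gamma)$. By Lemma \ref{lem:beams}(3), at most $Cn^2$ saddle connections have the given data.
\end{proof}

Put $B=3E+4$. Inequality \eqref{eq:S} and Lemmas \ref{lem:beams}(1), \ref{lem:fat} and \ref{lem:thin} give the main recursion.

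\begin{proposition}\label{prop:rec}
There is $C_2>0$ such that for every integer $n\geq2$ and every real $K\geq1$,
\[
N(2n-1)\leq C_2\big(K\,N(n)+n^{B}N(n/K)\big).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:flat}}
Put $\lambda=2\sqrt B$ and $a=\frac35\sqrt B$. Choose an integer $m_0\geq6$ so large that every $u\geq\log m_0$ satisfies
\begin{equation}\label{eq:m0}
u\geq a^2,\qquad C_2\big(e^{-\sqrt{Bu}/5}+e^{-Bu/5}\big)\leq1 .
\end{equation}
We prove by induction that, for all integers $m\geq1$,
\begin{equation}\label{eq:final}
N(m)\leq N(m_0)\exp\big(2\sqrt{B}\,(\log m)^{3/2}\big).
\end{equation}
This is clear for $m\leq m_0$. Let $m>m_0$, and denote the right side of \eqref{eq:final} by $M$. Put
\[
u=\log m,\qquad n=\lfloor m/2\rfloor+1,\qquad K=e^{a\sqrt u}.
\]
Then $m\leq2n-1$, $n\leq2m/3$ and $1\leq m/K<m$. Note that $\log(3/2)>2/5$, and that
\[
(u-v)^{3/2}\leq u^{3/2}-v\sqrt u\qquad\text{for }0\leq v\leq u .
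\]
The induction hypothesis therefore gives
\[
N(n)\leq Me^{-\frac25\lambda\sqrt u},\qquad N(n/K)\leq N(m/K)\leq Me^{-\lambda au}.
\]
We have $a-\frac25\lambda=-\frac15\sqrt B$ and $B-\lambda a=-\frac15B$. So Proposition \ref{prop:rec} and \eqref{eq:m0} yield
\[
N(m)\leq C_2M\big(e^{-\sqrt{Bu}/5}+e^{-Bu/5}\big)\leq M .
\]
This proves \eqref{eq:final}.

By Lemma \ref{lem:length}, there are at most $N(C_0L)$ saddle connections of length at most $L$. Since $(\log C_0L)^{3/2}=(\log L)^{3/2}+O(1+\sqrt{\log L})$ and $B<3E+5$, the theorem follows. \qed

\section{Billiards and proof of Theorem \ref{thm:main}}\label{sec:bill}

We first bound the number of words and the number of closed geodesics on a flat surface. Both reductions are known in other forms. The first is the argument with special words used in \cite{CHT}, and the second goes back to \cite{Kat}.

\begin{lemma}\label{lem:words}
The number $W(n)$ of words of length $n$ of geodesic segments in $S$ is at most $nN(n)$.
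\end{lemma}

\begin{proof}
Take a word of length $n$ and unfold it. An oriented line realizes the word if and only if each of the $n$ unfolded edges has its left endpoint strictly to the left of the line and its right endpoint strictly to the right. These are linear inequalities on the affine function that defines the line. So the set of lines realizing the word is connected.

The word has at most two extensions to the left, one for each of the other two sides of its first triangle. Suppose that both occur. By connectedness, some line realizing the word passes through the common vertex of those two sides. The word is then the initial word of an $n$-beam. Hence $W(n+1)\leq W(n)+N(n)$ by Lemma \ref{lem:beams}. Since $W(1)=3F=N(0)$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:cyl}
The number of maximal cylinders of closed geodesics of length at most $L$ in $S$ is at most $N(C_0L)$.
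\end{lemma}

\begin{proof}
Since $S$ is oriented, the geodesics parallel and close to a closed geodesic are closed and have the same length. Push a closed geodesic to its left. It must reach $\Sigma$, since otherwise $S$ would contain points arbitrarily far from $\Sigma$. The limiting curve is a union of saddle connections of total length at most $L$. Any one of them determines the cylinder, which lies on its right. Now apply Lemma \ref{lem:length}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Triangulate $Q$ by $k-3$ diagonals, and glue it to its mirror image along the boundary. The result is a flat surface $S$ with $E=3k-6$, so that $B=9k-14$. Billiard orbits in $Q$ are the projections of geodesics in $S$.

Every generalized diagonal lifts to a saddle connection of the same length, so
\[
S_Q(L)\leq N(C_0L).
\]
A periodic orbit of length $\ell$ lifts to a closed geodesic of length $\ell$ or $2\ell$, and different bands lift to different maximal cylinders. By Lemma \ref{lem:cyl},
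\[
P_Q(L)\leq N(2C_0L).
\]
Between two reflections an orbit crosses each diagonal at most once. So a piece of orbit with $n$ reflections lifts to a segment whose word has length at most $kn$, and this word determines the sides that are hit. By Lemma \ref{lem:words},
\[
p_Q(n)\leq\sum_{m\leq kn}W(m)\leq(kn)^2N(kn).
\]
Now apply \eqref{eq:final}. Since $2\sqrt{9k-14}<6\sqrt k$, the polynomial factor and the constants inside the logarithms are absorbed into $C$. \qed

\section{Comparison with the rational situation}\label{sec:rational}

For rational polygons Theorem \ref{thm:main} is weaker than Masur's quadratic bound. The simplest rational example nevertheless shows that thin saddle connections cannot be left out of the argument.

Let $S=\C/(\Z+i\Z)$, with $0$ marked and with edges $1$, $i$ and $1+i$. For $q\geq2$, the saddle connection $\gamma_q$ with vector $q+i$ has $|\gamma_q|=2q-3$. About $n/2$ of the $\gamma_q$ satisfy $n\leq|\gamma_q|<2n$. All of these lie in the $n$-beam adjacent to the edge $1$, and they belong to $\mathcal S$ by the symmetry $z\mapsto-z$. So a single beam can split into a number of pieces of order $n$ when the length is doubled. These $\gamma_q$ are thin for every $K$, with $\sigma$ the edge $-1$.

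In general, the exponent $3/2$ comes from balancing the two terms of Proposition \ref{prop:rec}. A polynomial bound would follow if the factor $n^B$ there could be replaced by a fixed power of $K$ and the recursion summed over the dyadic values of $K$. The obstacle is that one short saddle connection may be charged at many different scales, and we have no better bound for their number than Proposition \ref{prop:scales}.

\appendix
\section{Orders of magnitude of a linear form}\label{app}

The following lemma is a variant of an observation of Goemans on geometrically decreasing sequences of subset sums; see \cite{Rad}.

\begin{lemma}\label{lem:forms}
Let $\xi\in\R^d$ and $H\geq1$, and let $\Lambda=\{c\in\Z^d:\|c\|_1\leq H\}$. The nonzero numbers among $|c\cdot\xi|$, $c\in\Lambda$, lie in a union of at most $d\,\big(2+\log_2(dH^d)\big)$ dyadic intervals.
\end{lemma}

\begin{proof}
Choose $c_1,\dots,c_d\in\Lambda$ successively, so that $c_i$ minimizes $|c\cdot\xi|$ among the elements of $\Lambda$ outside the span of $c_1,\dots,c_{i-1}$. Put $t_i=|c_i\cdot\xi|$. Then $t_1\leq\dots\leq t_d$.

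Let $c\in\Lambda$ be nonzero, and let $i$ be the least index such that $c$ lies in the span of $c_1,\dots,c_i$. By the choice of $c_i$ we have $|c\cdot\xi|\geq t_i$. Write $c=\sum_{j\leq i}\lambda_jc_j$. By Cramer's rule, each $\lambda_j$ is a quotient of two $i\times i$ integer determinants whose columns have $\ell^1$-norm at most $H$. Hence $|\lambda_j|\leq H^d$, and
\[
t_i\leq|c\cdot\xi|\leq dH^d\,t_i .
\]
If $c\cdot\xi\neq0$, then $t_i>0$. The interval $[t_i,dH^dt_i]$ meets at most $2+\log_2(dH^d)$ dyadic intervals, and there are at most $d$ values of $i$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CHT} J. Cassaigne, P. Hubert, S. Troubetzkoy, \emph{Complexity and growth for polygonal billiards}, Ann. Inst. Fourier 52 (2002), 835--847.

\bibitem{GKT} G. Galperin, T. Kr\"uger, S. Troubetzkoy, \emph{Local instability of orbits in polygonal and polyhedral billiards}, Comm. Math. Phys. 169 (1995), 463--473.

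\bibitem{Gut} E. Gutkin, \emph{Billiard dynamics: an updated survey with the emphasis on open problems}, Chaos 22 (2012), 026116.

\bibitem{GH} E. Gutkin, N. Haydn, \emph{Topological entropy of polygon exchange transformations and polygonal billiards}, Ergodic Theory Dynam. Systems 17 (1997), 849--867.

\bibitem{GR} E. Gutkin, M. Rams, \emph{Growth rates for geometric complexities and counting functions in polygonal billiards}, Ergodic Theory Dynam. Systems 29 (2009), 1163--1183.

\bibitem{GT} E. Gutkin, S. Troubetzkoy, \emph{Directional flows and strong recurrence for polygonal billiards}, Pitman Res. Notes Math. Ser. 362 (1996), 21--45.

\bibitem{Has} B. Hasselblatt, \emph{Problems in dynamical systems and related topics}, MSRI Publications 54 (2007).

\bibitem{KKVW} A. Kanigowski, P. Kunde, K. Vinhage, D. Wei, \emph{Slow entropy of higher rank abelian unipotent actions}, arXiv preprint (2020).

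\bibitem{KVW} A. Kanigowski, K. Vinhage, D. Wei, \emph{Slow entropy of some parabolic flows}, Comm. Math. Phys. 370 (2019), 449--474.

\bibitem{Kat} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. 111 (1987), 151--160.

\bibitem{Kat5} A. Katok, \emph{Five most resistant problems in dynamics}, MSRI--Evans lecture, Berkeley (2004).

\bibitem{KT} A. Katok, J.-P. Thouvenot, \emph{Slow entropy type invariants and smooth realization of commuting measure-preserving transformations}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 323--338.

\bibitem{KNT} T. Kr\"uger, A. Nogueira, S. Troubetzkoy, arXiv preprint on the complexity and slow entropy of polygonal billiards.

\bibitem{Mas1} H. Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, in Holomorphic Functions and Moduli I, Springer (1988), 215--228.

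\bibitem{Mas2} H. Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems 10 (1990), 151--176.

\bibitem{Rad} T. Radzik, \emph{Newton's method for fractional combinatorial optimization}, Proc. 33rd IEEE Symposium on Foundations of Computer Science (1992), 659--669.

\bibitem{Sch1} D. Scheglov, \emph{Growth of periodic orbits and generalized diagonals for typical triangular billiards}, J. Mod. Dyn. 7 (2013), 31--44.

\bibitem{Sch2} D. Scheglov, \emph{Complexity growth of a typical triangular billiard is weakly exponential}, J. Anal. Math. 142 (2020), 105--124.

\bibitem{Thu} W. Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. 1 (1998), 511--549.

\end{thebibliography}

\end{document}
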